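\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=28mm]{geometry}
\numberwithin{equation}{section}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lemma}[Thm]{Lemma}
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Claim}{Claim}[Thm]
\newenvironment{claimproof}{\par\noindent$\vdash$\ \ }{\hfill$\dashv$\par\medskip}
\newenvironment{items}{\begin{list}{}{\leftmargin=4em\labelwidth=3em\labelsep=.7em}}{\end{list}}
\newcommand{\nitem}[1]{\refstepcounter{equation}\item[\textup{(\theequation)}]\label{#1}}
\newcommand{\cont}{2^{\aleph_0}}
\newcommand{\res}{{\restriction}}
\newcommand{\cat}{{}^\frown}
\newcommand{\pair}[1]{\langle #1\rangle}
\newcommand{\NMSC}{\mathsf{NMSC}}
\newcommand{\calY}{\mathcal Y}
\DeclareMathOperator{\cf}{cf}
\DeclareMathOperator{\otp}{otp}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Esc}{Esc}
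\DeclareMathOperator{\code}{code}

\title{The normal Moore space conjecture\\ and the size of the continuum}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Fleissner constructed a normal nonmetrizable Moore space from the Continuum
Hypothesis. Tall asked whether all normal Moore spaces can be metrizable when
$\cont=\aleph_2$.

We show that they cannot. If every normal Moore space is metrizable, then there
is a regular uncountable $\theta\leq\cont$ such that every stationary subset of
$\theta$ reflects at a regular cardinal. In particular, there is a weakly Mahlo
cardinal $\leq\cont$.

Our space is built on a tree of countable elementary submodels. Its
nonmetrizability is proved by means of iterated stationarity quantifiers.
\end{abstract}

\section{Introduction}

We work in $\mathsf{ZFC}$, and all spaces are $T_1$. Stationary sets and the
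pressing down lemma are as in \cite{Jech}. A {\it development} of a space is a
sequence $\pair{\mathcal G_n:n<\omega}$ of open covers such that, for each point
$x$, the sets $\bigcup\{G\in\mathcal G_n:x\in G\}$ form a neighborhood base at
$x$. A {\it Moore space} is a regular space with a development. The normal Moore
space conjecture, which goes back to Jones \cite{Jones}, is the assertion
\begin{items}
\item[$\NMSC$:] {\it Every normal Moore space is metrizable.}
\end{items}

The following is known about its consistency (see \cite{history} for the
history).

\begin{Thm}\label{known}
{\rm (1) (Nyikos \cite{Nyikos})} The Product Measure Extension Axiom, which is
consistent relative to a strongly compact cardinal, implies $\NMSC$.

{\rm (2) (Dow, Tall and Weiss \cite{DTW})} $\NMSC$ holds after adding
supercompact many Cohen reals.

{\rm (3) (Fleissner \cite{Fleissner})} $\NMSC$ implies that
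$\cont\geq\aleph_2$ and that there is an inner model with a measurable cardinal.
\end{Thm}

The continuum is very large in (1) and (2). Tall \cite{Tall} asked whether
$\NMSC$ is consistent with $\cont=\aleph_2$. As far as we know, no lower bound
on the continuum better than the one in (3) has been derived from $\NMSC$.

Say that a regular uncountable cardinal $\theta$ has {\it regular reflection}
if, for every stationary $S\subseteq\theta$, there is a regular uncountable
cardinal $\nu<\theta$ such that $S\cap\nu$ is stationary in $\nu$. Such a
$\theta$ is weakly Mahlo (see Corollary~\ref{mahlo}). Thus the following
theorem answers Tall's question negatively.

\begin{Thm}\label{main}
Suppose that no regular uncountable $\theta\leq\cont$ has regular reflection.
Then there is a normal metacompact Moore space which is not metrizable.
\end{Thm}

The form of our result is suggested by the work of Fuchino, Ottenbreit Maschio Rodrigues and
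Sakai \cite{FOS} on reflection down to the continuum. They interpret the
stationarity quantifier {\it internally}, admitting only those small subsets of
a model which are also its elements. They show that the resulting reflection
principle for $\mathcal P_\kappa(\lambda)$ makes the continuum weakly Mahlo, by
way of a property called $2$-stationarity. Regular reflection is the version of
that property for sets of ordinals.

We consider the traces $Z\cap s$ of a set $Z$ on the
countable elements $s$ of a model. If these traces belong to the model, pressing
down confines them to a finite set, and this produces the intersections of
neighborhoods which we need. If some trace does not belong to the model, it
determines a regular cardinal $\theta\leq\cont$, and we use the failure of
regular reflection at $\theta$. The theorems of \cite{FOS} themselves are used
only in Corollary~\ref{reflection}.

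The closest earlier work is Fleissner's \cite{Fleissner}, which builds on Navy's
\cite{Navy}. From there we take the shape of the space, the use of stationarily
branching trees, and the concluding appeal to a partition theorem. The use of an
Ulam matrix in Claim~\ref{large} follows the pattern of the classical arguments
about descendingly incomplete ultrafilters \cite{KP}. The main new step is the
construction in Section~\ref{interlacing}, which allows such an argument to be
carried out with two nodes of a tree in place of an ultrafilter.

We finish this section with two combinatorial tools.

\begin{Thm}[Todor\v{c}evi\'c \cite{Tod}]\label{rho}
There is $\rho:[\omega_1]^2\to\omega$ such that
$\{\xi<\delta:\rho(\xi,\delta)\leq n\}$ is finite for all $\delta<\omega_1$ and
$n<\omega$, and
$\rho(\alpha,\beta)\leq\max\{\rho(\alpha,\gamma),\rho(\beta,\gamma)\}$ for all
$\alpha<\beta<\gamma<\omega_1$.
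\end{Thm}

The second tool is a form of the matrices of Ulam and Hajnal \cite{Hajnal}.

\begin{Lemma}\label{ulam}
Suppose that $\theta\geq\omega_2$ is regular and does not have regular
reflection. Then there are a stationary set $S\subseteq\theta$ of limit
ordinals, limit ordinals $\lambda_\alpha\leq\alpha$ for $\alpha\in S$, and
injections $e_\beta:S\cap\beta\to\theta$ for $\beta<\theta$, such that
\begin{items}
\nitem{u1} $e_\beta(\alpha)<\lambda_\alpha$ for all $\alpha\in S\cap\beta$;
\nitem{u2} $|\xi|^+<\theta$ whenever $\alpha\in S$ and $\xi<\lambda_\alpha$;
\end{items}
and one of the following holds:
\begin{items}
\item[\rm(A)] every $\alpha\in S$ has cofinality $\omega$, and either
$\lambda_\alpha=\alpha$, or $\lambda_\alpha$ is a cardinal of cofinality
$\omega$ whose successor is $\theta$;
\item[\rm(B)] $\cf(\lambda_\alpha)>\omega$ for every $\alpha\in S$.
\end{items}
\end{Lemma}

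\begin{proof}
If $\theta=\lambda^+$, let $S$ consist of the ordinals of cofinality $\omega$
strictly between $\lambda$ and $\theta$. Put $\lambda_\alpha=\lambda$ and take
any injections $e_\beta$ into $\lambda$.

Suppose that $\theta$ is a limit cardinal. Take a stationary $S$ which reflects
at no regular uncountable cardinal. We may assume that $S$ consists of
uncountable cardinals, and that either all or none of them have cofinality
$\omega$. Put $\lambda_\alpha=\alpha$. We define regressive injections $e_\beta$
by recursion, using G\"odel's pairing function $\Gamma$, under which infinite
cardinals are closed. For $\beta\leq\omega_1$ the domain is empty. Let
$e_{\beta+1}(\alpha)=\Gamma(0,e_\beta(\alpha))$ for $\alpha\in S\cap\beta$, and
let $e_{\beta+1}(\beta)=\Gamma(1,0)$ if $\beta\in S$.

For a limit $\beta>\omega_1$, take a club $C\subseteq\beta$ with $0\in C$ such
that $\otp(C\cap\alpha)<\alpha$ for all $\alpha\in C\cap S$. If $\beta$ is
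regular, $C$ can be chosen disjoint from $S$. Otherwise choose $C$ of order type
$\cf(\beta)$ with all its nonzero elements above $\cf(\beta)$. For
$\alpha\in S\cap C$, put $e_\beta(\alpha)=\Gamma(1,\otp(C\cap\alpha))$. If
$\alpha\in S$ lies strictly between consecutive elements $\eta<\eta'$ of $C$,
put $e_\beta(\alpha)=\Gamma(0,\Gamma(\eta,e_{\eta'}(\alpha)))$.
\end{proof}

\section{Moore spaces over trees}\label{spaces}

Let $T$ be a nonempty set of finite sequences closed under initial segments.
A {\it move} at $\sigma\in T$ is a $t$ with $\sigma\cat t\in T$. Assume that the
set of moves at each node carries a proper $\sigma$-ideal, and call the sets
outside the ideal {\it positive}. Let $T_n$ be the set of nodes of length $n$,
and let $X$ be the set of infinite branches of $T$. Put
$[\sigma]=\{x\in X:\sigma\subseteq x\}$ and $[Z]=\bigcup_{\sigma\in Z}[\sigma]$.

A {\it positive tree of height $n\geq1$} is a nonempty
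$W\subseteq\bigcup_{l\leq n}T_l$, closed under initial segments, such that
$W(\sigma)=\{t:\sigma\cat t\in W\}$ is positive for all $\sigma\in W$ of length
$<n$. We write $W_n=W\cap T_n$.

Suppose that for each $m\geq1$ and $Z\subseteq T_m$ we are given a function
$h_{m,Z}:X\to\omega$ which is locally constant. That is, every $x\in X$ has an
initial segment $\sigma$ such that $h_{m,Z}$ is constant on $[\sigma]$. Say that
$\sigma\in T_n$ {\it admits} $\pair{m,Z}$ if $m\leq n$ and $h_{m,Z}(x)\leq n$
for all $x\in[\sigma]$. Then every branch has an initial segment which admits
$\pair{m,Z}$, and all extensions of such a node admit $\pair{m,Z}$ as well.

An {\it edge} is a pair $\{\sigma,\tau\}\subseteq T_n$, for some $n\geq1$, such
that $\sigma(0)\neq\tau(0)$ and
\begin{items}
\nitem{edge} $\sigma\res m\in Z\Leftrightarrow\tau\res m\in Z$ whenever both
$\sigma$ and $\tau$ admit $\pair{m,Z}$.
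\end{items}
Let $E$ be the set of edges. We topologize $X\cup E$ by making the edges
isolated and taking as further basic open sets
\[
O(\sigma)=[\sigma]\cup\{e\in E:\text{some member of $e$ extends }\sigma\},
\qquad\emptyset\neq\sigma\in T.
\]
Here a node counts as an extension of itself.

\begin{Prop}\label{space}
{\rm (1)} $X\cup E$ is a normal metacompact Moore space.

{\rm (2)} Suppose that, for every $n\geq1$ and every positive tree $W$ of height
$n$, some two elements of $W_n$ form an edge. Then $X\cup E$ is not metrizable.
\end{Prop}

For (2) we need the following standard observation.

\begin{Lemma}\label{fubini}
For every $g:X\to\omega\setminus\{0\}$ there are $n$ and a positive tree $W$ of
height $n$ with $W_n\subseteq\{x\res n:g(x)=n\}$.
\end{Lemma}

\begin{proof}
Call the elements of $\{x\res n:g(x)=n\}$ $n$-good. By downward recursion, call
a shorter node $\sigma$ $n$-good if $\sigma\cat t$ is $n$-good for a positive set
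of $t$. If $\emptyset$ is $n$-good, let $W$ consist of the nodes all of whose
initial segments are $n$-good. If $\emptyset$ is $n$-good for no $n\geq1$, then
$\sigma$-completeness lets us choose $x\in X$ recursively so that $x\res l$ is
$n$-good for no $n\geq\max\{l,1\}$. This fails for $l=n=g(x)$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{space}]
(1): An edge whose members have length $n$ belongs to no $O(\sigma)$ with
$|\sigma|>n$. Hence the space is $T_1$, and the covers
$\{O(\sigma):\sigma\in T_{n+1}\}\cup\{\{e\}:e\in E\}$ form a development. Given
an open cover, take the sets $O(\sigma)$ for the minimal $\sigma$ such that
$O(\sigma)$ lies in a member of the cover, together with the singletons of
edges. This is an open refinement of order at most $3$. So the space is
metacompact.

Let $Z\subseteq T_m$. For each $x\in X$ choose $\sigma_x\subseteq x$ which
admits $\pair{m,Z}$. If $x\in[Z]$ and $y\in X\setminus[Z]$, then
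$O(\sigma_x)\cap O(\sigma_y)=\emptyset$ by \eqref{edge}. Hence
$O_Z=\bigcup_{x\in[Z]}O(\sigma_x)$ is clopen, and
$[Z]\subseteq O_Z\subseteq\bigcup_{\sigma\in Z}O(\sigma)$.

Now let $A,A'$ be disjoint closed sets, and put
$Z_m=\{\sigma\in T_m:O(\sigma)\cap A'=\emptyset\}$. The open sets $A\cap E$ and
$O_{Z_m}$, $m\geq1$, cover $A$, and their closures miss $A'$. There is such a
countable cover of $A'$ too. Subtracting from the $i$-th member of each cover
the closures of the members of the other with index $\leq i$, we separate $A$
and $A'$. So the space is normal, and hence regular.

(2): The sets $[\sigma]$, $\sigma\in T_1$, form a discrete family of closed
sets. In a metrizable space they would have pairwise disjoint open neighborhoods
$U_\sigma$. Choose $g(x)\geq1$ with $O(x\res g(x))\subseteq U_{x\res1}$, and
take $W$ as in Lemma~\ref{fubini}. An edge $\{\sigma,\tau\}\subseteq W_n$ would
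lie in both $U_{\sigma\res1}$ and $U_{\tau\res1}$, although
$\sigma\res1\neq\tau\res1$.
\end{proof}

\section{Internal traces on countable models}\label{traces}

We assume the hypothesis of Theorem~\ref{main} until its proof is complete. In
this section we define $T$ and the functions $h_{m,Z}$.

Let $H=\mathcal H((2^{\cont})^+)$, equipped with $\in$ and a well-ordering
$\lhd$. A {\it model} is a countable elementary substructure of $H$. For models,
$M\in M'$ implies $M\subseteq M'$. Fix for each model $M$ an enumeration
$\pair{M(j):j<\omega}$ without repetitions. We also fix the $\lhd$-least choice
of each of the following:
\begin{items}
\nitem{fix1} objects $S$, $\lambda_\alpha$, $e_\beta$ as in Lemma~\ref{ulam},
for each regular $\theta$ with $\omega_2\leq\theta\leq\cont$ (the cardinal
$\theta$ will be clear from the context);
\nitem{fix2} an increasing cofinal map $C_\gamma:\cf(\gamma)\to\gamma$, for each
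limit $\gamma\leq\cont$;
\nitem{fix3} an injection $\code_s:\mathcal P(s)\to\cont$, for each countable
$s\in H$.
\end{items}

For $Z\subseteq H$ and a model $M$, let
\[
\Ext(Z,M)=\{s\in H: s\text{ is countable and }Z\cap s\notin M\}.
\]
Say that $Z$ is {\it internal to $M$} if $M\cap\Ext(Z,M)=\emptyset$.

A {\it variable of type $\kappa$} is a pair $\pair{f,\kappa}$, where
$\kappa\leq\cont$ is an ordinal of uncountable cofinality and
$f:\cont\to\kappa$. It {\it escapes $M$ at} $v<\cont$ if
$f(v)\geq\sup(M\cap\kappa)$. Let $\Esc(v,\theta,M)$ be the set of variables of
type $<\theta$ which escape $M$ at $v$.

\begin{Lemma}\label{escape}
Suppose that $M$ is a model and $v\in\cont\setminus M$. Then some variable in
$M$ escapes $M$ at $v$. The least type of such a variable is a regular cardinal.
\end{Lemma}

\begin{proof}
Let $\zeta\leq\cont$ be the least ordinal in $M$ above $v$. Since
$M\cap\zeta\subseteq v$, the ordinal $\zeta$ is a limit of uncountable
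cofinality. Let $f(u)=u$ for $u<\zeta$, and $f(u)=0$ otherwise. Then
$\pair{f,\zeta}\in M$ escapes $M$ at $v$. If $\pair{f,\kappa}\in M$ is any
variable escaping $M$ at $v$, then so does $\pair{g,\cf(\kappa)}\in M$, where
$g(u)=\min\{i:f(u)<C_\kappa(i)\}$.
\end{proof}

If $Z$ is not internal to $M$, we define:
\begin{items}
\nitem{jv} $j(Z,M)$ is the least $j$ with $M(j)\in\Ext(Z,M)$, and
$v(Z,M)=\code_s(Z\cap s)$ for $s=M(j(Z,M))$;
\nitem{kk} among the variables in $M$ which escape $M$ at $v(Z,M)$, consider
those of least type; $k(Z,M)$ is the least $k$ such that $M(k)$ is one of them.
\end{items}
Lemma~\ref{escape} applies here, since $s\in M$ and $Z\cap s\notin M$ give
$v(Z,M)\notin M$.

For regular $\theta\leq\cont$, let
$\calY_\theta=\{Y\prec H:\theta\subseteq Y,\ |Y|=\theta\}$. This is a club in
$\mathcal P_{\theta^+}(H)$. For each $Y\in\calY_\theta$ fix a well-ordering of
$Y$ of type $\theta$, and let $Y\res\gamma$ be its initial segment of type
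$\gamma$.

We now define $T$. A move at a node of length $l$ is called a move in
{\it round $l$}. A move in round $0$ is a model $M_0$. Given $M_0$, call
$k<\omega$ {\it active} if $M_0(k)$ is a variable whose type is a regular
cardinal $\geq\omega_2$. Put $p_k=100^{k+1}$. For active $k$, with $p=p_k$ and
$M_0(k)=\pair{f,\theta}$, the rounds from $p-1$ to $7p$ are as follows.
\begin{items}
\nitem{move1} A move in round $p-1$ is a pair $\pair{M,Y}$ of a model $M$ and
some $Y\in\calY_\theta$. A set $A$ of moves is positive if, for stationarily
many $M\in[H]^{\aleph_0}$, there are stationarily many $Y$ with
$\pair{M,Y}\in A$.
\nitem{move2} A move in round $l$, $p\leq l\leq7p$, is a model $M\subseteq Y$,
where $Y$ comes from round $p-1$. If $l=p$ and (A) holds for $\theta$, we also
require $\sup(M\cap\theta)\in S$. A set of moves is positive if it is stationary
in $[Y]^{\aleph_0}$.
\end{items}
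The extra requirement in \eqref{move2} leaves a stationary set of moves, since
$S$ is then a stationary set of ordinals of cofinality $\omega$. All other
rounds, including round $0$, are {\it free}. In a free round the moves are all
models, and positive means stationary in $[H]^{\aleph_0}$. Note that
$T\subseteq H$.

For $x\in X$, let $M_l$ be the model played in round $l$. Let $<_l$ be the fixed
well-ordering of $Y$ in the rounds \eqref{move2}, and $\lhd$ in all other
rounds. For $B\subseteq H$ put
\[
\ind_x(l,B)=
\begin{cases}
0,&\text{if }M_l\cap B=\emptyset;\\
j+1,&\text{if $M_l(j)$ is the $<_l$-least element of }M_l\cap B.
\end{cases}
\]
Intervals $(\beta,\theta)$ and $[\beta,\theta)$ below are intervals of ordinals.

For $m\geq1$ and $Z\subseteq T_m$, let $h_{m,Z}(x)$ be the largest of the
following finitely many numbers. We always include, with $p=p_m$,
\begin{items}
\nitem{h1} $p_{m+1}$; \ $\ind_x(l,\Ext(Z,M_{l+20p}))$ for $1\leq l\leq10p+1$;
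\ and $\ind_x(30p+1,\{Z\cap M_{10p}\})$.
\end{items}
If $Z$ is internal to $M_0$, there is nothing more. Otherwise let
$j=j(Z,M_0)$, $v=v(Z,M_0)$ and $k=k(Z,M_0)$, and include
\begin{items}
\nitem{h2} $j+1$; \ $p_{k+1}$; \ and $\ind_x(0,\{Z\cap M_0(i)\})$ for $i<j$.
\end{items}
Further, for each $i\leq k$ such that $M_0(i)$ is a variable $\pair{f,\theta}$,
put $\beta=f(v)$ and $p=p_i$, and include
\begin{items}
\nitem{h3} $\ind_x(0,(\beta,\theta))$; \ and $\rho(M_0\cap\omega_1,\beta)$, if
$\theta=\omega_1$ and $M_0\cap\omega_1<\beta$;
\nitem{h4} if $i$ is active: $\ind_x(l,[\beta,\theta))$ for $1\leq l\leq8p$;
\nitem{h5} if $i$ is active: $\ind_x(l,\Esc(v,\theta,M_{l+d}))$ for
$d\in\{p,3p\}$ and $1\leq l\leq d$;
\nitem{h6} if $i$ is active, (A) holds for $\theta$, and
$\alpha=\sup(M_p\cap\theta)<\beta$: the number
$\ind_x(p,(e_\beta(\alpha),\lambda_\alpha))$.
\end{items}
These numbers depend only on an initial segment of $x$ whose length is
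determined by $m$, $Z$ and $M_0$. Hence $h_{m,Z}$ is locally constant.

\section{Stationarity quantifiers and interlacing nodes}\label{interlacing}

Fix a positive tree $W$ of height $n$ and an integer $K\geq2$. In this section
we choose $\sigma^1,\ldots,\sigma^K\in W_n$. In the next section we show that
two of them form an edge if $K$ is large.

By pressing down at each node, starting from the root, we may assume:
\begin{items}
\nitem{w1} For $\sigma\in W$ of length $<n$, the sequence $\pair{M(j):j<n}$ is
the same for the models $M$ of all moves in $W(\sigma)$. We denote its range by
$F(\sigma)$.
\nitem{w2} The finite set
$\{\xi<M\cap\omega_1:\rho(\xi,M\cap\omega_1)\leq n\}$ is the same for all
$M\in W(\emptyset)$.
\end{items}
Put $F(\sigma)=\emptyset$ for $\sigma\in W_n$. By \eqref{w1} at the root,
$M_0(k)$ for $k<n$ does not depend on $M_0\in W(\emptyset)$. So all nodes of $W$
agree on which rounds below $n$ are free, and on the variable $\pair{f,\theta}$
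attached to each of the other rounds.

We think of the nodes $\sigma^a$ as being built by $K$ cooperating players. A
player may postpone a decision by keeping a whole family of nodes. A
{\it position} is a family $\pair{\sigma_i:i\in I}$ of nodes of $W$ of the same
length. Each index $i$ has a {\it window} $P(i)\subseteq H$. There are three
kinds of positions:
\begin{items}
\item[(I)] $I$ is a singleton, and the window is $H$.
\item[(II)] $I\subseteq\calY_\theta$ is stationary, and $P(Y)=Y$.
\item[(III)] $I\subseteq\calY_\theta\times\theta$, and
$I_Y=\{\gamma:\pair{Y,\gamma}\in I\}$ is stationary in $\theta$ for stationarily
many $Y$. Here $P(Y,\gamma)=Y\res\gamma$.
\end{items}
To {\it shrink} a position is to pass to a subfamily of the same kind.

\begin{Lemma}\label{shrink}
Each of the following can be achieved by shrinking.

{\rm (1)} A given finite subset of $H$ is included in all windows.

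{\rm (2)} A given function assigning to each index a finite subset of its window
is constant.

{\rm (3)} For kind {\rm (III)}: a given function $g$ with $g(Y,\gamma)<\gamma$,
or with values below a fixed ordinal $<\theta$, is constant.
\end{Lemma}

\begin{proof}
A finite set is included in club many $Y$, and then in $Y\res\gamma$ for all
large $\gamma$. This gives (1). For (2) and (3) in kind (III), first use Fodor's
lemma to make the function constant on a stationary subset of each stationary
$I_Y$. The constant value is a finite subset of $Y$, or an ordinal in
$\theta\subseteq Y$. Now press down on $Y$. In kind (II) only the last step is
needed, and kind (I) is trivial.
\end{proof}

The players share a finite set $Q\subseteq H$, the {\it list}, which starts
empty and only grows. Each player starts with the single node $\emptyset$. In
each round $l<n$, the players $1,\ldots,K$ take their turns in this order. A
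turn has three steps.
\begin{items}
\nitem{t1} Shrink the position so that $Q$ is included in all windows.
\nitem{t2} Form a new position according to the rules below. Each new index has
a parent $i$ among the old indices. Its node is $\sigma_i\cat t$ for some
$t\in W(\sigma_i)$ whose model includes $Q$.
\nitem{t3} Shrink the new position so that $F(\sigma_i)\cap P(i)$ is constant,
and add the elements of this set to $Q$.
\end{items}
By \eqref{t1}, the condition on $t$ in \eqref{t2} leaves a positive set of
moves. This condition is understood in all the rules.

In a {\it free round}, the position is of kind (I). The player extends its node
and adds the extended node to $Q$.

Now let $k$ be active, $p=p_k$ and $M_0(k)=\pair{f,\theta}$. The following rules
apply to those of the rounds from $p-1$ to $7p$ which are below $n$.

\medskip\noindent{\it Round $p-1$.}
The player has a single node $\sigma$. It chooses $M$ such that
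$I=\{Y:\pair{M,Y}\in W(\sigma)\}$ is stationary, and passes to the position of
kind (II) with $\sigma_Y=\sigma\cat\pair{M,Y}$. It adds $\pair{f,\theta}$
to~$Q$.

\medskip\noindent{\it Round $p$.}
The new position is of kind (III). Its indices are pairs $\pair{Y,\alpha}$ with
parent $Y$ and with $\alpha\in S$.

In case (A), $\alpha$ ranges over the ordinals $\sup(M\cap\theta)$ with
$Q\subseteq M\in W(\sigma_Y)$. These form a stationary subset of $S$. Let
$\sigma_{Y,\alpha}=\sigma_Y\cat M$ for one such $M$ with
$\sup(M\cap\theta)=\alpha$.

In case (B), $\alpha$ ranges over all of $S$. Let $t_\alpha$ be the variable of
type $\lambda_\alpha$ whose value at $u$ is $e_{f(u)}(\alpha)$ if $\alpha<f(u)$,
and $0$ otherwise. Since $f,\theta,\alpha\in Y$, we have $t_\alpha\in Y$. Let
$\sigma_{Y,\alpha}=\sigma_Y\cat M$ for some $M$ with $t_\alpha\in M$.

\medskip\noindent{\it Rounds $l$ with $p<l<7p$.}
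Unless $l=3p$, the player keeps its indices and extends each node. In all these
rounds, including $l=3p$, it then does the following before step \eqref{t3}.
\begin{items}
\nitem{bounds} For each $\kappa<\theta$ which is the type of a variable in $Q$,
shrink the position so that $\sup(M_l\cap\kappa)$ is constant, and add this
ordinal to $Q$.
\end{items}

\noindent{\it Round $3p$.}
Before this round begins, each player shrinks its position so that the
following ordinal, computed from $\sigma=\sigma_{Y,\alpha}$, is constant:
\begin{equation}\label{xi}
\sup(F(\sigma\res p)\cap\lambda_\alpha)\ \text{ in case (A)},\qquad
\sup(M_{2p}\cap\lambda_\alpha)\ \text{ in case (B)}.
\end{equation}
This is possible since the ordinal is below $\lambda_\alpha\leq\alpha$. Let
$\xi$ be the largest of the $K$ constants, and let
$\mu=\max\{\omega_1,|\xi|^+\}$. By \eqref{u2}, $\mu<\theta$. Add some variable
of type $\mu$ to $Q$.

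For $\gamma<\theta$ of cofinality $\mu$, let $w_\gamma=\pair{g_\gamma,\mu}$,
where $g_\gamma(u)$ is the least $i<\mu$ such that
\begin{equation}\label{w}
\{\eta\in S\cap\gamma\cap f(u):e_{f(u)}(\eta)<\xi\}\subseteq C_\gamma(i).
\end{equation}
There is such an $i$, because the set on the left has size at most $|\xi|<\mu$.

In its turn the player changes indices. The new indices are the pairs
$\pair{Y,\gamma}$ such that the old section $I_Y$ is stationary and
$\gamma<\theta$ has cofinality $\mu$. We have $w_\gamma\in Y$ by elementarity.
Choose $\alpha(Y,\gamma)\in I_Y$ so large that
\begin{equation}\label{visible}
\gamma<\alpha(Y,\gamma)\quad\text{and}\quad w_\gamma\in Y\res\alpha(Y,\gamma).
\end{equation}
The parent of $\pair{Y,\gamma}$ is $\pair{Y,\alpha(Y,\gamma)}$. The node of the
parent is extended by a model which contains $w_\gamma$.

\medskip\noindent{\it Round $7p$.}
By \eqref{bounds}, $\sup(M_{6p}\cap\mu)$ has a constant value $\delta^a<\mu$ on
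the position of player $a$. Before the round begins, each player $a$ shrinks its
position so that $C_\gamma(\delta^a)$ has a constant value $\varepsilon^a$.

In its turn, player $a$ selects a single index $\pair{Y,\gamma^a}$, and we put
$\alpha^a=\alpha(Y,\gamma^a)$, using that player's function from round $3p$.
The index is selected so that $\gamma^a$ is above
$\varepsilon^1,\ldots,\varepsilon^K$ and above $\alpha^1,\ldots,\alpha^{a-1}$.
The player extends the selected node, which returns it to kind (I), and adds
$\alpha^a$ to $Q$. Thus
\begin{equation}\label{between}
\varepsilon^b<\alpha^a<\gamma^b\qquad\text{for all }a<b.
\end{equation}

This completes the rules. After round $n-1$, each player $a$ selects an index of
its final position. Let $\sigma^a\in W_n$ be the corresponding node, fix
$x^a\in[\sigma^a]$, and let $M^a_l$ be the model of $x^a$ in round $l$.
Following the parents backwards, we obtain for each $l<n$ an index whose node is
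$\sigma^a\res l$. Let $P^a_l$ be its window, and put
\[
V^a_l=M^a_l\cap P^a_l,\qquad D^a_l=F(\sigma^a\res l)\cap P^a_l.
\]
Write $\pair{a,l}$ for the turn of player $a$ in round $l$. By construction:
\begin{items}
\nitem{c1} $V^a_l$ includes the list as it stands at the beginning of the turn
$\pair{a,l}$;
\nitem{c2} for $l\geq1$, the elements of $D^a_l$ are on the list at the end of
the turn $\pair{a,l-1}$;
\nitem{c3} $V^a_l$ is an initial segment of $M^a_l$ in the ordering $<_l$ of
$x^a$;
\nitem{c4} if round $l$ is free, then $\sigma^a\res(l+1)$, and hence $M^a_l$,
belongs to $M^b_{l'}$ for every later turn $\pair{b,l'}$.
\end{items}

The next lemma lets two players pass information forward from round $0$. For
$a<b$ and $1\leq L<n$, consider their turns
\begin{equation}\label{turns}
\pair{b,0},\ \pair{a,1},\ \pair{b,1},\ \ldots,\ \pair{a,L},\ \pair{b,L}.
\end{equation}

\begin{Lemma}\label{chain}
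Suppose that a set $B^c_l\subseteq H$ is given for each turn $\pair{c,l}$ in
\eqref{turns}, and that $M^b_0\cap B^b_0=\emptyset$. Suppose also that, whenever
$\pair{c',l'}$ is immediately followed by $\pair{c,l}$ in \eqref{turns},
\[
\ind_{x^c}(l,B^c_l)\leq n\qquad\text{and}\qquad
B^c_l\cap D^c_l\subseteq B^{c'}_{l'}.
\]
Then $V^c_l\cap B^c_l=\emptyset$ for all turns in \eqref{turns}.
\end{Lemma}

\begin{proof}
Otherwise let $\pair{c,l}$ be the first counterexample and $\pair{c',l'}$ its
predecessor. Let $t$ be the $<_l$-least element of $M^c_l\cap B^c_l$. By
\eqref{c3}, $t\in P^c_l$. By the bound on $\ind_{x^c}$ and \eqref{w1},
$t\in F(\sigma^c\res l)$. So $t\in D^c_l$, and hence $t\in B^{c'}_{l'}$. The
turn $\pair{c',l'}$ comes after $\pair{c,l-1}$. Thus $t\in V^{c'}_{l'}$ by
\eqref{c2} and \eqref{c1}. This contradicts the choice of $\pair{c,l}$.
\end{proof}

\section{The size of the continuum}

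We keep the notation of Section~\ref{interlacing}.

\begin{Prop}\label{internal}
Suppose that $a<b$ and that both $\sigma^a$ and $\sigma^b$ admit $\pair{m,Z}$.
Then:

{\rm (1)} $Z$ is internal to $M^b_0$.

{\rm (2)} For $p=p_m$ and $c\in\{a,b\}$, there is $j<n$ with
$Z\cap M^c_{10p}=M^c_{30p+1}(j)$.
\end{Prop}

\begin{proof}
All the numbers \eqref{h1}--\eqref{h6} for $x^a$ and for $x^b$ are at most $n$.

(1): Put $M=M^a_0$ and $M'=M^b_0$. Then $M\in M'$ by \eqref{c4}, and
$M(i)=M'(i)$ for $i<n$ by \eqref{w1}. Suppose that $Z$ is not internal to $M'$.
Let $j=j(Z,M')$, $v=v(Z,M')$ and $k=k(Z,M')$. By \eqref{h2}, $j<n$ and
$k<p_{k+1}\leq n$. Write $M'(k)=M(k)=\pair{f,\theta}$ and $\beta=f(v)$. Then
$\theta$ is a regular uncountable cardinal, and
\begin{equation}\label{start}
M'\cap[\beta,\theta)=\emptyset,\qquad M'\cap\Esc(v,\theta,M')=\emptyset.
\end{equation}

\begin{Claim}\label{same}
$Z$ is not internal to $M$, $v(Z,M)=v$, and $k(Z,M)\geq k$.
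\end{Claim}
\begin{claimproof}
Since $M\subseteq M'$, we have $M(j)\in\Ext(Z,M)$. Suppose that $i<j$ and $M(i)$
is countable. Then $Z\cap M(i)\in M'$. By \eqref{h2} for $x^b$, this set is one
of the first $n$ elements of $M'$, so it belongs to $M$. Thus $j(Z,M)=j$ and
$v(Z,M)=v$.

Suppose that $i=k(Z,M)<k$, and write $M(i)=M'(i)=\pair{g,\kappa}$. The variable
$\pair{f,\theta}\in M$ escapes $M$ at $v$, so $\kappa\leq\theta$. By the
definition of $k$, the variable $\pair{g,\kappa}$ does not escape $M'$ at $v$.
So $M'$ meets the interval $(g(v),\kappa)$. By \eqref{h3} for $x^b$, one of the
first $n$ elements of $M'$ lies in this interval. That element belongs to $M$,
although $\pair{g,\kappa}$ escapes $M$ at $v$. This is a contradiction.
\end{claimproof}

By the Claim, the bounds \eqref{h3}--\eqref{h6} for $i=k$ are available for
both $x^a$ and $x^b$, with the same $v$, $\beta$ and $\theta$. The next two
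Claims leave no possible value for $\theta$, and so they prove (1).

\begin{Claim}
$\theta\neq\omega_1$.
\end{Claim}
\begin{claimproof}
Suppose that $\theta=\omega_1$. Put $\delta=M\cap\omega_1$ and
$\delta'=M'\cap\omega_1$, so that $\delta<\delta'\leq\beta$. By \eqref{h3},
$\rho(\delta,\beta)\leq n$, and either $\delta'=\beta$ or
$\rho(\delta',\beta)\leq n$. In both cases $\rho(\delta,\delta')\leq n$, by
Theorem~\ref{rho}. So $\delta$ belongs to the set \eqref{w2} computed for $M'$.
But the same set computed for $M$ is a subset of $\delta$.
\end{claimproof}

\begin{Claim}\label{large}
$\theta<\omega_2$.
\end{Claim}
\begin{claimproof}
Suppose that $\theta\geq\omega_2$. Then $k$ is active. Put $p=p_k$. Since
$100p\leq n$, all rounds from $p-1$ to $8p$ were played. We use the notation of
these rounds, and put $\alpha=\alpha^a$ and $\gamma=\gamma^b$.

Apply Lemma~\ref{chain} with $L=8p$ and with all $B^c_l$ equal to
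$[\beta,\theta)$. Its hypotheses hold by \eqref{start} and \eqref{h4}. The
ordinal $\alpha<\theta$ was put on the list in round $7p$, so it belongs to
$V^b_{8p}$. Therefore
\begin{equation}\label{below}
\alpha<\beta.
\end{equation}

Next we show that, for $d\in\{p,3p\}$ and $c\in\{a,b\}$,
\begin{equation}\label{noescape}
V^c_d\cap\Esc(v,\theta,M^c_{2d})=\emptyset.
\end{equation}
We apply Lemma~\ref{chain} with $L=d$, $B^b_0=\Esc(v,\theta,M')$, and
$B^c_l=\Esc(v,\theta,M^c_{l+d})$ for $l\geq1$. In view of \eqref{start} and
\eqref{h5}, only the inclusions $B^c_l\cap D^c_l\subseteq B^{c'}_{l'}$ have to
be checked. If $l'=0$, the inclusion follows from $M'\subseteq M^a_{1+d}$.
Suppose that $l'\geq1$, and let $t\in D^c_l$ be a variable of type
$\kappa<\theta$. By \eqref{c2}, $t$ is on the list before round $d$. Since
$p<l'+d<7p$, rule \eqref{bounds} puts the ordinal
$\sup(M^{c'}_{l'+d}\cap\kappa)<\kappa$ on the list before the turn
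$\pair{c,l+d}$. Hence
\[
\sup(M^{c'}_{l'+d}\cap\kappa)\leq\sup(M^c_{l+d}\cap\kappa).
\]
So $t\in B^c_l$ implies $t\in B^{c'}_{l'}$. This proves \eqref{noescape}.

We now show that
\begin{equation}\label{small}
e_\beta(\alpha)<\xi.
\end{equation}
The index of player $a$ from the end of round $p$ until its turn in round $3p$
is of the form $\pair{Y,\alpha}$. So it suffices to show that $e_\beta(\alpha)$
is below the ordinal \eqref{xi} for this index.

In case (A), $\alpha=\sup(M^a_p\cap\theta)$. Moreover, $M^a_p\cap\lambda_\alpha$
is cofinal in $\lambda_\alpha$. This is clear if $\lambda_\alpha=\alpha$.
Otherwise $\lambda_\alpha$ has cofinality $\omega$, and it belongs to $M^a_p$
because $\theta$ does. So $M^a_p$ meets the interval
$(e_\beta(\alpha),\lambda_\alpha)$. By \eqref{h6} and \eqref{below},
$F(\sigma^a\res p)$ meets this interval too, which gives \eqref{small}.

In case (B), we have $t_\alpha\in M^a_p=V^a_p$, and the type $\lambda_\alpha$ of
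$t_\alpha$ is below $\theta$. By \eqref{below}, the value of $t_\alpha$ at $v$
is $e_\beta(\alpha)$. So \eqref{noescape} for $d=p$ gives
$e_\beta(\alpha)<\sup(M^a_{2p}\cap\lambda_\alpha)$, and again \eqref{small}
follows.

Finally, $w_\gamma\in V^b_{3p}$ by \eqref{visible} and the choice of the model
in round $3p$. By \eqref{noescape} for $d=3p$,
\[
g_\gamma(v)<\sup(M^b_{6p}\cap\mu)=\delta^b.
\]
By \eqref{between}, \eqref{below} and \eqref{small}, $\alpha$ belongs to the
left side of \eqref{w} for $u=v$. Hence
$\alpha<C_\gamma(g_\gamma(v))<C_\gamma(\delta^b)=\varepsilon^b$. This
contradicts \eqref{between}.
\end{claimproof}

(2): Let $p=p_m$. By \eqref{h1}, $100p\leq n$. All rounds $l$ with
$7p<l<100p-1$ are free. Put $L=10p+1$, $B^b_0=\Ext(Z,M^b_0)$, and
$B^c_l=\Ext(Z,M^c_{l+20p})$ for $l\geq1$. By \eqref{c4}, the models used here
increase along \eqref{turns}, so the sets $B^c_l$ decrease. The other hypotheses
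of Lemma~\ref{chain} hold by (1) and \eqref{h1}. Since
$M^c_{10p}\in M^c_{10p+1}=V^c_{10p+1}$, the Lemma gives
$Z\cap M^c_{10p}\in M^c_{30p+1}$. By the last number in \eqref{h1}, this set is
one of the first $n$ elements of $M^c_{30p+1}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Let $T$ and $h_{m,Z}$ be as in Section~\ref{traces}. By
Proposition~\ref{space}, it suffices to find an edge inside $W_n$ for a given
positive tree $W$ of height $n$. By Ramsey's theorem, choose $K$ so that every
coloring of the pairs from $\{1,\ldots,K\}$ with $n^3$ colors has a
monochromatic triangle. Let $\sigma^1,\ldots,\sigma^K$ be as in
Section~\ref{interlacing}. Their first moves are distinct by \eqref{c4}.

Suppose that no two of these nodes form an edge. For each pair $a<b$, there is
then some $\pair{m,Z_{ab}}$, admitted by $\sigma^a$ and $\sigma^b$, such that
$Z_{ab}$ contains exactly one of $\sigma^a\res m$ and $\sigma^b\res m$. By
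Proposition~\ref{internal},\,(2), there are $j,j'<n$ such that, for $p=p_m$,
\[
Z_{ab}\cap M^a_{10p}=M^a_{30p+1}(j),\qquad
Z_{ab}\cap M^b_{10p}=M^b_{30p+1}(j').
\]
Color the pair by $\pair{m,j,j'}$, and let $a<b<c$ be a monochromatic triangle.
Then
\[
Z_{ab}\cap M^a_{10p}=Z_{ac}\cap M^a_{10p},\qquad
Z_{ac}\cap M^c_{10p}=Z_{bc}\cap M^c_{10p}.
\]
Round $10p-1$ is free and $m<10p$. So by \eqref{c4}, the nodes $\sigma^a\res m$,
$\sigma^b\res m$, $\sigma^c\res m$ belong to both $M^a_{10p}$ and $M^c_{10p}$.
Hence $Z_{ab}$, $Z_{ac}$ and $Z_{bc}$ agree on these three nodes. Thus $Z_{ac}$
contains exactly one of any two of them, which is impossible.
\end{proof}

\begin{Cor}\label{mahlo}
Suppose that every normal metacompact Moore space is metrizable. Then there is a
weakly Mahlo cardinal $\theta\leq\cont$ in which the weakly Mahlo cardinals are
stationary. In particular, $\NMSC$ is inconsistent with $\cont=\aleph_2$.
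\end{Cor}

\begin{proof}
By Theorem~\ref{main}, some $\theta\leq\cont$ has regular reflection. We argue
as for $2$-stationarity in \cite[Lemma 4.3]{FOS}. If $\theta=\lambda^+$, the
interval $(\lambda,\theta)$ reflects at no regular cardinal. So $\theta$ is a
limit cardinal. If $S\subseteq\theta$ is stationary and $C\subseteq\theta$ is
club, then every reflection point of $S\cap C$ belongs to $C$. So $S$ reflects
at stationarily many regular cardinals. Apply this first to the set of cardinals
below $\theta$, and then to the set of weakly inaccessible cardinals below
$\theta$.
\end{proof}

The Laver-generic large cardinals of \cite{FOS} lead to three possible sizes of
the continuum: $\aleph_1$, $\aleph_2$, or very large. Corollary~\ref{mahlo}
shows that only the last of these sizes is compatible with $\NMSC$. It also
shows that the following reflection principles, written in the notation of
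\cite{FOS}, refute $\NMSC$.

\begin{Cor}\label{reflection}
Each of $\mathsf{RP}(\omega_2)$,
$\mathsf{SDLS}^-(\mathcal L^{\aleph_0}_{stat},{<}\,\aleph_2)$ and
$\mathsf{SDLS}^-(\mathcal L^{\aleph_0}_{stat},{<}\,\cont)$ implies that there is
a normal nonmetrizable Moore space.
\end{Cor}

\begin{proof}
Each of them implies $\cont\leq\aleph_2$. For the first, this is a theorem of
Todor\v{c}evi\'c (see \cite[Theorem 37.18]{Jech}). For the others, see the proof
of Proposition 2.1 and Corollary 2.3 in \cite{FOS}. Now apply
Corollary~\ref{mahlo}.
\end{proof}

\end{document}
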